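\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Qb}{\bar{\mathbb Q}}
\newcommand{\Qs}{\bar{\mathbb Q}^{*}}
\newcommand{\OL}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bX}{\mathbf X}
\newcommand{\ff}{\mathfrak f}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
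\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}

\title{Uniform bounds for integral points on moduli schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We deduce from Vojta's truncated height inequality, of which a proof was recently announced, that the number of semistable abelian varieties of given dimension and conductor over a number field is bounded independently of the conductor. We obtain analogous results for curves and for integral points on Hilbert moduli schemes. The geometric input is an unconditional Arakelov inequality for subvarieties of powers of $A_g$ and $M_g$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the size of the finite sets appearing in the Shafarevich conjecture, proved by Faltings~\cite{Fal83a}. For a finite set $S$ of rational primes put $N_S=\prod_{p\in S}p$. Von K\"anel--Kret~\cite{vKK19} bounded the number of $\ZZ[1/N_S]$-points of a Hilbert moduli scheme by an explicit polynomial in $N_S$. In general such a bound has to grow with $S$, because any finite set of rational points becomes integral when $S$ is large enough. Our aim is to show that the number of points which really use the primes in $S$ does not grow at all. We treat all number fields, and we also treat the moduli of all abelian varieties and of all curves.

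\paragraph{Vojta's inequality.} Our arithmetic results assume Vojta's conjecture with truncated counting function for points of bounded degree \cite[Conj 2.3]{Voj98}. We denote it by $(V)$ and we recall it in Section~\ref{sec:results}. A proof of $(V)$ was announced by OpenAI~\cite[Thm A]{OAI26}; see also \cite[Thm 2.2]{JOP26} for the statement. We have not verified that proof, and so we carry $(V)$ as a hypothesis. It is our only hypothesis, and we claim no unconditional version of the theorems below.

\subsection{Results}

Let $K$ be a number field and let $g\geq 1$ be an integer. Our first theorem is a uniform version of the Shafarevich conjecture for unpolarized abelian varieties.

\medskip
\noindent{\bf Theorem A.} \emph{Assume $(V)$. There is a constant $c=c(K,g)$ such that, for every ideal $\ff\subseteq\OL_K$, at most $c$ isomorphism classes of semistable abelian varieties over $K$ of dimension $g$ have conductor $\ff$.}
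\medskip

\noindent The constant depends neither on the size of $\ff$ nor on the number of its prime factors. For curves it is enough to prescribe the set of bad primes.

\medskip
\noindent{\bf Theorem B.} \emph{Assume $(V)$ and $g\geq 2$. There is a constant $c=c(K,g)$ such that, for every finite set $\Sigma$ of primes of $K$, at most $c$ isomorphism classes of curves over $K$ of genus $g$ are semistable and have bad reduction exactly at the primes in $\Sigma$.}
\medskip

Next let $\mathcal M$ be a Hilbert moduli stack in the sense of \cite{vKK19}. Let $Z$ be a variety over $\ZZ$ such that $Z_{\ZZ[1/m]}$ is a Hilbert moduli scheme of a presheaf $\mathcal P$ on $\mathcal M$. We write $|\mathcal P|_{\Qb}$ for the supremum of the numbers of $\mathcal P$-level structures on the objects of $\mathcal M(\Qb)$, and $h_\phi(P)$ for the stable Faltings height of the abelian variety underlying a point $P$ of $Z$.

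\medskip
\noindent{\bf Theorem C.} \emph{Assume $(V)$, and let $d\geq1$ and $\eps>0$. There is a constant $c=c(\mathcal M,d,\eps)$ with the following property. If $[K:\QQ]\leq d$ and $S$ contains the primes which divide $m$ or ramify in $K$, then}
$$|\{P\in Z(\OL_K[1/N_S]);\ h_\phi(P)\geq \eps\log N_S\}|\leq c\,|\mathcal P|_{\Qb}.$$

\noindent In contrast to the bounds in \cite{vKK19}, our constants are not explicit.

\paragraph{Applications.} Our results already give new information for $K=\QQ$ and $g=1$.

\medskip
\noindent{\bf Corollary.} \emph{Assume $(V)$. There are an absolute constant $c$ and constants $c(g)$ such that the following holds for every integer $N\geq 1$.
\begin{itemize}
\item[(i)] At most $c$ semistable elliptic curves over $\QQ$ have conductor $N$.
\item[(ii)] The elliptic curves over $\QQ$ of conductor $N$ which have no quadratic twist of smaller conductor have at most $c$ distinct $j$-invariants.
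\item[(iii)] If $N$ is square-free, then at most $c(g)$ newforms of weight two for $\Gamma_0(N)$ have a coefficient field of degree at most $g$.
\item[(iv)] At most $c$ triples of coprime positive integers satisfy $x+y=z$ and $\textnormal{rad}(xyz)=N$.
\end{itemize}}

\noindent For comparison, the number of elliptic curves over $\QQ$ of conductor $N$ is $O(N^{1/2+\eps})$ by Brumer--Silverman~\cite{BS96} and $O(N^{0.224})$ by Helfgott--Venkatesh~\cite{HV06}. The bound which is usually conjectured is $O(N^\eps)$. Serre~\cite{Ser97} asked for a power saving in the number of newforms with coefficient field of bounded degree. Jeong--Oh--Park~\cite{JOP26} deduced from $(V)$ an asymptotic formula for the number of elliptic curves of conductor at most $X$. The usual application of $(V)$ to a moduli scheme bounds the height of its $S$-integral points by $O(\log N_S)$, and this yields only a polynomial bound for their number. We do not know of an earlier bound, conditional or not, which is independent of the conductor. Over function fields, Caporaso's uniform bound~\cite{Cap02} for families of curves depends on the number of bad fibers.

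\subsection{Idea of proofs}

Let $Y$ be a moduli scheme and let $P_1,\dotsc,P_n$ be $S$-integral points of $Y$. The truncated counting function in $(V)$ counts each prime once, however many boundary components are met at that prime. For the point $(P_1,\dotsc,P_n)$ of $Y^n$ it is therefore at most $\log N_S$, for every $n$. If each $P_i$ has height at least $\eps\log N_S$, then the height of this point grows linearly in $n$. So for large $n$ the point lies in the exceptional set of $(V)$.

The work consists in dealing with this exceptional set. If the number of points is unbounded as $S$ varies, then for each $n$ such tuples are dense in a subvariety $W\subseteq Y^n$ on which each coordinate still moves when the preceding ones are fixed. We prove in Proposition~\ref{prop:arakelov} that on a log resolution $(X,D)$ of $W$ the class
\begin{equation}\label{eq:intro}
K_X+D-\tfrac{1}{4g^2}(\LL_1+\dotsb+\LL_n)
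\end{equation}
is pseudo-effective, where $\LL_i$ is the pullback of a fixed ample class from the $i$-th factor. What matters is that the constant is independent of $n$ and of $W$. Then $(V)$ applied to $(X,D)$ gives a contradiction.

For abelian varieties the statement on \eqref{eq:intro} needs a hypothesis on the monodromy, and Theorem~B has no literal analogue because of products. We verify the hypothesis for simple abelian varieties which degenerate and for abelian varieties with real multiplication. Theorem~A for principally polarized varieties then follows by splitting off the factor of largest conductor. To remove the polarization, we apply this case to quotients of $A^8$ by isotropic subgroups and we deduce that only finitely many endomorphism rings occur.

Applying a Diophantine conjecture to fibered powers is an idea of Caporaso--Harris--Mazur~\cite{CHM97}, which Abramovich~\cite{Abr97} adapted to integral points. The inequality $(V)$ was applied to $A_g$ by Abramovich--V\'arilly-Alvarado~\cite{AV17}, and to blow-ups of $(\mathbb P^1)^n$ in \cite{JOP26}. Our proof of \eqref{eq:intro} builds on the Arakelov inequalities and positivity arguments of Faltings~\cite{Fal83b}, Esnault--Viehweg~\cite{EV90} and Zuo~\cite{Zuo00}. The isotropic subgroups are modelled on those of Zarhin~\cite{Zar85}.

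\subsection{Organization of the paper}

\paragraph{Outline.} Section~\ref{sec:moduli} introduces the moduli schemes, and Section~\ref{sec:results} contains the precise results. In Sections~\ref{sec:monodromy} and \ref{sec:arakelov}, which do not use $(V)$, we study monodromy groups and prove the Arakelov inequality. We apply $(V)$ in Section~\ref{sec:generic} and we complete the proofs in Section~\ref{sec:proofs}.

\paragraph{Conventions and notation.} Number fields are subfields of $\Qb\subset\CC$. The letters $S$ and $T$ denote finite sets of rational primes. Curves of genus $g$ are smooth, projective and geometrically connected. Countable sets may be finite. We write $h_F$ for the stable Faltings height.

\section{Moduli schemes and heights}\label{sec:moduli}

\paragraph{The variety $Y$.} We treat two cases in parallel. In case (A), let $\mathcal Y$ be the moduli scheme over $\ZZ[1/3,\zeta_3]$ of principally polarized abelian schemes of dimension $g\geq1$ with symplectic level $3$ structure. In case (C), let $\mathcal Y$ be the moduli scheme of curves of genus $g\geq2$ with such a structure on the Jacobian. Put $Y=\mathcal Y_{\Qb}$.

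In case (A), let $\bar Y$ be the Satake compactification and let $\LL$ be its Hodge bundle \cite[V.2]{FC90}. In case (C), let $\bar Y$ be the normalization of $\bar M_g$ in $Y$, over which the universal curve extends to a stable curve \cite{Del85}, and let $\LL$ be the class $\kappa=12\lambda-\delta$. In both cases $\bar Y$ is projective and $\LL$ is ample; see \cite{CH88} for $\kappa$. We fix a Weil height $h\geq 1$ on $\bar Y(\Qb)$ associated to $\LL$.

\paragraph{Bad primes.} Let $A$ be an abelian variety, or a curve of genus $g\geq2$, over $\Qb$. We denote by $\Sigma(A)$ the set of primes $p$ such that $A$ fails to have potentially good reduction at some place above $p$. We call $A$ \emph{$(d,S)$-integral} if it has a model with good reduction outside $S$ over a number field which has degree at most $d$ and is unramified outside $S$. For $P\in Y(\Qb)$ with underlying object $A$, we put $\Sigma(P)=\Sigma(A)$ and we write $\QQ(P)$ for the residue field of the image of $P$ in $\mathcal Y$.

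\begin{lemma}\label{lem:height}
There is a constant $c$ such that all $P\in Y(\Qb)$ satisfy $$\log N_{\Sigma(P)}\leq c\,[\QQ(P):\QQ]\,h(P).$$ In case (A) the underlying abelian variety $A$ also satisfies $h_F(A)\leq c\,h(P)$.
\end{lemma}
\begin{proof}
Embed $\bar Y$ in a projective space by a multiple of $\LL$, and spread it out to a compactification of $\mathcal Y$ over some ring $\ZZ[1/3m,\zeta_3]$. The boundary is cut out by finitely many forms, and one of them, say $f$, does not vanish at $P$. If $p\in\Sigma(P)$ and $p\nmid 3m$, then $f$ vanishes on the reduction of $P$ at some place above $p$. The product formula gives the first inequality. The second one holds since $h_F(A)-h(P)=O(\log(1+h(P)))$ by \cite[V.4]{FC90}.
\end{proof}

\paragraph{Fields of definition.} If an abelian variety $A$ over $K$ is semistable outside $T$, then we write $\ff(A)$ for the prime-to-$T$ part of its conductor. The exponents of $\ff(A)$ are the toric ranks of the reductions. Hence they are at most $\dim A$ and they depend only on $A_{\Qb}$. Moreover $\ff$ is invariant under isogeny, multiplicative in products, and compatible with extensions of $K$ which are unramified outside $T$. The next two lemmas are well-known.

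\begin{lemma}\label{lem:fields}
Let $K$, $T$ and $g$ be given.
\begin{itemize}
\item[(i)] If $A,A'$ are abelian varieties over $K$ of dimension at most $g$, then all homomorphisms $A_{\Qb}\to A'_{\Qb}$ are defined over an extension of $K$ of degree at most $3^{16g^4}$ which is unramified wherever $A$ and $A'$ are both semistable.
\item[(ii)] There is a finite Galois extension $K_g/K$, unramified outside $T$, over which all geometric homomorphisms and abelian subvarieties are defined, for all abelian varieties over $K$ of dimension at most $g$ which are semistable outside $T$.
\item[(iii)] A principally polarized abelian variety of dimension $g$, or a curve of genus $g\geq2$, over $\Qb$ has at most $c(K,T,g)$ models over $K$ which are semistable outside $T$.
\end{itemize}
\end{lemma}
\begin{proof}
The Galois group acts on $\Hom(A_{\Qb},A'_{\Qb})$ through a finite subgroup of $\GL_r(\ZZ)$ with $r\leq 4g^2$, and this subgroup embeds in $\GL_r(\FF_3)$. At a semistable prime not dividing $\ell$, inertia acts unipotently on $\Hom(T_\ell A,T_\ell A')$ and therefore trivially on $\Hom(A_{\Qb},A'_{\Qb})$. This proves (i). Assertion (ii) follows from (i) and Hermite's theorem, since abelian subvarieties are images of endomorphisms. Any two models in (iii) become isomorphic over $K_g$; here an isomorphism of curves is determined by its effect on Jacobians. The automorphism group has order at most $3^{4g^2}$, and so the number of cocycles of $\Gal(K_g/K)$ is bounded.
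\end{proof}

\begin{lemma}\label{lem:points}
In case (A), let $A$ be $(d,S)$-integral, let $A\to A'$ be an isogeny of degree $m$, and let $P\in Y(\Qb)$ have underlying abelian variety $A'$. Then $\Sigma(P)=\Sigma(A)\subseteq S$, the degree of $\QQ(P)$ is bounded in terms of $d,g,m$, and $\QQ(P)$ is unramified at all primes not dividing $3mN_S$. In case (C) the same holds with $m=1$ if the curve underlying $P$ is $(d,S)$-integral.
\end{lemma}
\begin{proof}
Adjoin $\zeta_3$ and the $3m$-torsion points of $A$, or of the Jacobian, to the field of definition of a suitable model. In case (A), apply Lemma~\ref{lem:fields}~(i) to the polarization.
\end{proof}

\section{Statement of main results}\label{sec:results}

Let $X$ be a smooth projective geometrically connected variety over a number field $K_0$, and let $D\subset X$ be a normal crossings divisor. Choose integral models and height functions. For $x\in (X-D)(\Qb)$ with residue field $K_0(x)$ we put
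$$N^{(1)}(D,x)=\frac{1}{[K_0(x):\QQ]}\sum_w\log N(w),\qquad \delta(x)=\frac{\log|\textnormal{disc}\,K_0(x)|}{[K_0(x):\QQ]},$$
where $w$ runs over the finite places of $K_0(x)$ at which $x$ reduces into the closure of $D$.

\medskip
\noindent{\bf Hypothesis $(V)$.} \emph{For all such $(X,D)$, all big divisors $L$, all $r\geq1$ and all $\eta>0$, there are a proper closed subset of $X$ containing $D$ and a constant $c$ such that
$$h_{K_X+D}(x)\leq N^{(1)}(D,x)+\delta(x)+\eta\, h_L(x)+c$$
for all $x\in X(\Qb)$ outside this subset with $[K_0(x):K_0]\leq r$.}
\medskip

Our first result is uniform over all number fields of bounded degree.

\begin{theorem}\label{thm:large}
Assume $(V)$. Let $g,d\geq 1$, let $\eps>0$ and let $\mathcal M$ be a Hilbert moduli stack. Then the number of isomorphism classes of each of the following kinds of objects over $\Qb$ is bounded independently of $S$.
\begin{itemize}
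\item[(i)] Principally polarized simple abelian varieties $A$ of dimension $g$ which are $(d,S)$-integral and satisfy $N_{\Sigma(A)}\geq N_S^\eps$.
\item[(ii)] Curves $C$ of genus $g\geq 2$ which are $(d,S)$-integral and satisfy $N_{\Sigma(C)}\geq N_S^\eps$.
\item[(iii)] Objects $(A,\iota,\varphi)$ of $\mathcal M(\Qb)$ such that $A$ is $(d,S)$-integral and $h_F(A)\geq\eps\log N_S$.
\end{itemize}
\end{theorem}

The second result gives Theorems A and B when $T$ is empty.

\begin{theorem}\label{thm:cond}
Assume $(V)$. For all $K$, $T$ and $g$ there is a constant $c$ as follows.
\begin{itemize}
\item[(i)] For each ideal $\ff\subseteq\OL_K$, at most $c$ isomorphism classes of abelian varieties $A$ over $K$ of dimension $g$ are semistable outside $T$ and satisfy $\ff(A)=\ff$.
\item[(ii)] For each set $\Sigma$ of primes of $K$, at most $c$ isomorphism classes of curves over $K$ of genus $g\geq2$ are semistable outside $T$ and have $\Sigma$ as their set of bad primes outside $T$.
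\end{itemize}
\end{theorem}

\begin{remark}
Neither semistability nor the exact value of the conductor can be dropped from Theorem~A. Take semistable elliptic curves $E_1,\dotsc,E_n$ over $\QQ$ with distinct $j$-invariants, and let $q$ be the product of all primes $p\geq5$ which are bad for some $E_i$. The quadratic twists of the $E_i$ by $q$ have conductors $2^a3^bq^2$ with $a\leq8$ and $b\leq5$, so that at least $n/54$ of them have the same conductor. Further, if $E$ is semistable and has bad reduction wherever some $E_i$ does, then the $n$ semistable surfaces $E\times E_i$ have the same bad primes.
\end{remark}

\section{Monodromy groups}\label{sec:monodromy}

In this section we are in case (A). Let $V\subseteq Y$ be an irreducible closed subvariety. Choose a very general point $x\in V(\CC)$ with abelian variety $A_x$, and put $H=H^1(A_x,\QQ)$. Let $G_V\subseteq\GL(H)$ be the identity component of the Zariski closure of the monodromy over the smooth locus of $V$. It does not change when $V$ is replaced by a smooth connected variety dominating $V$. It is a semisimple normal subgroup of the derived group of the Mumford--Tate group $M$ of $A_x$, see \cite[Thm 1]{And92}.

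We also use the theorem of the fixed part \cite[4.1.2]{Del71}: for a smooth projective family over a smooth connected variety, a global flat section of the cohomology which lies in a step of the Hodge filtration at one point does so at every point. In particular, a map to $Y$ with finite monodromy is constant.

We say that $V$ has \emph{simple monodromy} if $G_V$ is almost simple over $\QQ$. The argument with weights in the next proof goes back to Satake and Deligne, see \cite[1.3]{Del79}.

\begin{lemma}\label{lem:simple}
Suppose that $\dim V>0$, and let $A$ be the geometric generic fiber over $V$. Then $V$ has simple monodromy in each of the following cases.
\begin{itemize}
\item[(a)] The abelian variety $A$ is simple and $V$ is not complete.
\item[(b)] The algebra $\End(A)\otimes\QQ$ contains a totally real field $L$ of degree $g$.
\end{itemize}
\end{lemma}
\begin{proof}
We begin with (a). As $A_x$ is simple, $H$ is an irreducible representation of $M$. Some curve in the smooth locus of $V$ runs into the boundary of $\bar Y$, and its local monodromy there is unipotent and nontrivial. Its logarithm is a nonzero nilpotent element $N\in\Lie(G_V)$. Let $M_1$ be a $\QQ$-simple factor of $M^{\rm der}$ in which $N$ has a nonzero component. It suffices to show that $M^{\rm der}$ has no other $\QQ$-simple factor $M_2$. Suppose that it has one.

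Let $\mu$ be the Hodge cocharacter. We claim that $\mu$ acts nontrivially on each simple ideal $\mathfrak m$ of $\Lie(M_1)_\CC$. Otherwise $\mathfrak m+\bar{\mathfrak m}$ has Hodge type $(0,0)$. Its real form is then compact, because $H$ is polarized, and so it contains no nonzero nilpotent element. But $N$ is rational and the Galois group permutes the simple ideals of $\Lie(M_1)_{\Qb}$ transitively, so that $N$ has a nonzero component in each of them. This proves the claim.

By minimality of $M$, the cocharacter $\mu$ acts nontrivially on some simple ideal $\mathfrak m_2$ of $\Lie(M_2)_\CC$. Choose an irreducible constituent $H'$ of $H_\CC$ on which $\mathfrak m_2$ acts nontrivially. The invariants $H^{M_1}$ form a proper subrepresentation of $H$ and hence they vanish. Thus some simple ideal $\mathfrak m_1$ of $\Lie(M_1)_\CC$ also acts nontrivially on $H'$. Write $H'=H_1\otimes H_2\otimes H_3$, where $H_1$ and $H_2$ are irreducible representations of $\mathfrak m_1$ and $\mathfrak m_2$, and the remaining ideals of $\Lie(M)_\CC$ act on $H_3$. For $i=1,2$ the component of $d\mu$ in $\mathfrak m_i$ is nonzero and has trace zero on $H_i$, and so it has at least two distinct rational eigenvalues. Then $\mu$ has at least three weights on $H'$. This is impossible, since it has only two weights on $H_\CC$.

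We now prove (b). The group $G_V$ is nontrivial, and it commutes with $L$ acting on $H\cong L^2$. Let $G_1$ be one of its $\QQ$-simple factors. A connected semisimple group acts trivially on an $L$-line, and therefore $H^{G_1}=0$. It follows that $G_1$ acts through the full group $\SL_2$ on each plane $H\otimes_{L,\sigma}\CC$. The centralizer of $G_1$ in $G_V$ then acts by scalars on these planes. So it is commutative, and $G_V=G_1$.
\end{proof}

\section{An Arakelov inequality for subvarieties of $Y^n$}\label{sec:arakelov}

Let $W\subseteq Y^n$ be an irreducible closed subvariety. Denote by $W_i$ the closure of its projection to the first $i$ factors, with $W_0$ a point, and by $V_i$ the closure of its projection to the $i$-th factor. We call $W$ a \emph{tower} if $\dim W_i>\dim W_{i-1}$ for $1\leq i\leq n$ and if, in case (A), each $V_i$ has simple monodromy.

Choose a smooth projective $X$ with a birational morphism to the closure of $W$ in $\bar Y^n$, such that the reduced preimage $D$ of $\bar Y^n-Y^n$ is a normal crossings divisor. Write $f_i:X\to\bar Y$ for the projections and put $\LL_i=f_i^*\LL$. In case (A) we also require that each $f_i$ lifts to a smooth toroidal compactification. We call $(X,D)$ a \emph{log resolution} of $W$.

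\begin{proposition}\label{prop:arakelov}
If $(X,D)$ is a log resolution of a tower $W\subseteq Y^n$, then the class $K_X+D-\frac1{4g^2}\sum_i\LL_i$ is pseudo-effective.
\end{proposition}

For the proof we work over $\CC$.

\subsection{Slopes}

A divisor on $X$ is pseudo-effective if and only if it has nonnegative degree on each movable curve class \cite[Thm 0.2]{BDPP13}. We fix such a class $\alpha$. For a nonzero torsion-free sheaf $\mathcal F$ we put $\deg\mathcal F=c_1(\mathcal F)\cdot\alpha$ and $\mu(\mathcal F)=\deg\mathcal F/\rk\mathcal F$, and we write $\mu_{\max}(\mathcal F)$ for the largest slope of a nonzero subsheaf. These numbers do not see closed subsets of codimension two. By \cite[Thm 4.2]{GKP16}, the reflexive tensor product satisfies
\begin{equation}\label{eq:tensor}
\mu_{\max}(\mathcal F\otimes\mathcal G)=\mu_{\max}(\mathcal F)+\mu_{\max}(\mathcal G).
\end{equation}
Let $\mathcal E$ be a vector bundle and let $\Lambda$ be a $\QQ$-divisor on $X$. We write $\mathcal E\succeq \Lambda$ if, for each morphism from a smooth projective curve $C$ to $X$ whose image is not contained in $D$, all quotient line bundles of $\mathcal E|_C$ have degree at least $\Lambda\cdot C$. This applies also to finite covers of $C$. So the $\QQ$-twisted bundle $\mathcal E\langle-\Lambda\rangle|_C$ is nef, and all quotient bundles of $\mathcal E|_C$ have slope at least $\Lambda\cdot C$.

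\begin{lemma}\label{lem:quot}
Suppose that $\mathcal E\succeq \Lambda$. If $\mathcal E\to\mathcal F$ is a generically surjective map to a nonzero torsion-free sheaf, then $\mu(\mathcal F)\geq \Lambda\cdot\alpha$.
\end{lemma}
\begin{proof}
Replacing $\mathcal F$ by the image does not increase the degree, so we may assume that the map is surjective. On a smooth modification of $X$, the pullback of $\mathcal F$ modulo torsion is a quotient bundle $\mathcal F'$ of the pullback of $\mathcal E$. The class $c_1(\mathcal F')-\rk(\mathcal F)\Lambda$ has nonnegative degree on all curves meeting a dense open subset, and hence it is pseudo-effective. The same is then true for its pushforward $c_1(\mathcal F)-\rk(\mathcal F)\Lambda$.
\end{proof}

Let $F_i\subseteq\CC(X)$ be the function field of $W_i$, and let $\Omega_i\subseteq\Omega^1_X(\log D)$ be the saturated subsheaf which is generically spanned by $dF_i$. The sheaves $Q_i=\Omega_i/\Omega_{i-1}$ are torsion-free, with generic fibers $\Omega_{F_i/F_{i-1}}\otimes\CC(X)\neq0$. As $\Omega_0=0$ and $\Omega_n=\Omega^1_X(\log D)$, it holds $(K_X+D)\cdot\alpha=\sum\deg Q_i$. Thus Proposition~\ref{prop:arakelov} follows if we prove for each $i$ that
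\begin{equation}\label{eq:goal}
\LL_i\cdot\alpha\leq 4g^2\deg Q_i.
\end{equation}

\subsection{Curves}

In case (C), the map $f_i$ gives a stable curve $\pi$ over $X$ with relative dualizing sheaf $\omega$. The following estimate is of the kind obtained in \cite{EV90}, and we include the short proof.

\begin{lemma}\label{lem:curves}
It holds $\pi_*\omega^{2}\succeq\LL_i/(4g(g-1))$.
\end{lemma}
\begin{proof}
Pull the family back to a curve $C$ as above, and let $\pi:\mathcal C\to C$ be the minimal desingularization. Denote by $\Phi$ the class of a fiber. We have $\LL_i\cdot C=(\omega\cdot\omega)$, and we put $a=(\omega\cdot\omega)/(4g(g-1))$. If $s$ is a section, then $(s\cdot s)=-(\omega\cdot s)$ and $(2g-2)s-\omega$ is orthogonal to $\Phi$. The Hodge index theorem shows that its square is at most zero, which means that $(\omega\cdot s)\geq a$. Any horizontal curve is dominated by a section after a finite base change, and $\omega$ has nonnegative degree on vertical curves. Hence $\omega-a\Phi$ is nef.

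If $N$ is a line bundle on $C$ of degree less than $a$, then $\omega\otimes\pi^*N^{-1}$ is nef and big. The Kawamata--Viehweg vanishing theorem and the Leray spectral sequence give $H^1(C,K_C\otimes\pi_*\omega^2\otimes N^{-1})=0$. By Serre duality there is no nonzero map $\pi_*\omega^2\to N$.
\end{proof}

The logarithmic cotangent bundle of the stack $\bar{\mathcal M}_g$ is $\pi_*\omega^2$, see \cite[\S2]{HM82}. So the differential of $f_i$ gives a map $\pi_*\omega^2\to\Omega_i$, and its composite with $\Omega_i\to Q_i$ is generically surjective. As $\LL_i\cdot\alpha\geq0$, Lemmas~\ref{lem:quot} and \ref{lem:curves} give \eqref{eq:goal} in case (C).

\subsection{Abelian varieties}

In case (A), let $(\mathcal H,\nabla)$ be the canonical extension to $X$ of the first de Rham cohomology of the abelian scheme given by $f_i$. The connection has logarithmic poles along $D$ with nilpotent residues. The Hodge subbundle $E\subset\mathcal H$ satisfies $\mathcal H/E\cong E^\vee$ and $\det E=\LL_i$, see \cite[V.2, VI.1]{FC90}, and it is nef by the Fujita--Kawamata theorem \cite{Kaw81}.

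\begin{proof}[Proof of \eqref{eq:goal} in case (A)]
1. We first bound two maximal slopes. The Kodaira--Spencer map gives a generically surjective map $E\otimes E\to Q_i$. By Lemma~\ref{lem:quot}, all torsion-free quotients of $Q_i$ have nonnegative degree. Hence each subsheaf of $Q_i$ has degree at most $\deg Q_i$, and $\deg Q_i\geq0$. The same lemma applies to the quotients of $E$, and we obtain
\begin{equation}\label{eq:mumax}
0\leq \mu_{\max}(Q_i)\leq\deg Q_i,\qquad \mu_{\max}(\mathcal H/E)\leq0.
\end{equation}

2. Next we filter $E$. At the generic point, $\mathcal H$ and $E$ descend to $F_i$-vector spaces $E^{-1}\supset E^0$, and $\nabla$ induces a relative connection $\nabla':E^{-1}\to E^{-1}\otimes\Omega_{F_i/F_{i-1}}$. For $j\geq0$ put
$$E^{j+1}=\{e\in E^j;\ \nabla' e\in E^j\otimes\Omega_{F_i/F_{i-1}}\}.$$
This chain of subspaces is constant from $j=g$ on, and $U=E^g$ is the largest $\nabla'$-stable subspace of $E^0$. Write $\mathrm{gr}^j=E^j/E^{j+1}$. For each $j\geq0$, the connection $\nabla'$ induces an injective linear map $\mathrm{gr}^j\to\mathrm{gr}^{j-1}\otimes\Omega_{F_i/F_{i-1}}$.

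We use the same letters for the corresponding saturated subsheaves of $\mathcal H$ and their quotients. Outside a closed subset of codimension two, all the $E^j$ and $\Omega_l$ are subbundles. There $\nabla$ induces an $\OL_X$-linear map $E^j\to(\mathcal H/E^j)\otimes(\Omega^1_X(\log D)/\Omega_{i-1})$. By its description at the generic point, this map induces an injection
$$\mathrm{gr}^j\hookrightarrow\mathrm{gr}^{j-1}\otimes Q_i.$$
Now \eqref{eq:tensor} and \eqref{eq:mumax} give $\mu_{\max}(\mathrm{gr}^j)\leq(j+1)\deg Q_i$ whenever $\mathrm{gr}^j\neq0$. The ranks of $\mathrm{gr}^0,\dotsc,\mathrm{gr}^{g-1}$ add up to at most $g$, and therefore
\begin{equation}\label{eq:sum}
\LL_i\cdot\alpha=\deg E\leq g^2\deg Q_i+\deg U.
\end{equation}

3. It remains to prove that $\deg U=0$, and here we use the monodromy. Choose a smooth dense open $W'\subseteq W_i$ on which all $E^j$ are subbundles, together with a morphism $W'\to W''$ which is a topological fibration with smooth connected fibers, such that $\CC(W'')$ is the algebraic closure of $F_{i-1}$ in $F_i$. Let $\Phi$ be the fiber through a very general point $x$. The image of $\pi_1(\Phi)$ is normal in $\pi_1(W')$. So the connected algebraic monodromy group of $\Phi$ is a normal $\QQ$-subgroup of $G=G_{V_i}$. It is nontrivial, because $\dim W_i>\dim W_{i-1}$ shows that the $i$-th projection is not constant on $\Phi$. As $V_i$ has simple monodromy, this subgroup is all of $G$.

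The bundle $U$ is flat along $\Phi$, and it follows that $U_x$ is stable under $G$. On a finite \'etale cover of $W'$ whose monodromy lies in $G$, the space $U_x$ then extends to a flat subbundle $U'$, say of rank $u$. The semisimple group $G$ acts trivially on $\wedge^uU_x$. A generator of this line thus defines a global flat section of $\wedge^u\mathcal H$. It lies in $\wedge^uE$ at $x$, and hence everywhere by the theorem of the fixed part. So $U'\subseteq E$. Being flat, $U'$ lies in each $E^j$, and comparing ranks gives $U'=U$.

Thus the saturated subsheaf $U\subseteq\mathcal H$ is stable under $\nabla$. The residues are nilpotent, so that $\det U$ carries a connection without poles. Hence $\deg U=0$, and \eqref{eq:sum} implies \eqref{eq:goal}. This finishes the proof of Proposition~\ref{prop:arakelov}.
\end{proof}

\section{Sequences of integral points}\label{sec:generic}

We use ultrapowers to produce towers from sequences of integral points.

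\subsection{Ultrapowers}

Fix a nonprincipal ultrafilter on the positive integers. A statement holds for \emph{almost all} $k$ if it holds on a member of this ultrafilter. For a field $F$, the ultrapower $F^*$ is the field of sequences in $F$ modulo equality for almost all $k$. The field $\Qs$ is algebraically closed. We recall three standard facts.

First, if $X$ is a variety over $\Qb$, then a point $P\in X(\Qs)$ is the class of a sequence $(P_k)$ in $X(\Qb)$. The \emph{locus} of $P$ is the smallest closed subvariety over $\Qb$ containing $P$. It is irreducible, and each of its dense open subsets contains $P_k$ for almost all $k$.

Second, an ultraproduct of sets whose cardinalities tend to infinity is uncountable.

Third, an abelian variety $\bA$ over $F^*$ spreads out over a finitely generated $F$-subalgebra of $F^*$. It therefore specializes to abelian varieties $A_k$ over $F$, which are well-defined for almost all $k$. Homomorphisms, isogenies and abelian subvarieties specialize in the same way. Conversely, objects which are parametrized by a scheme or stack of finite type can be assembled from sequences. This applies to curves of genus $g$, to principally polarized abelian varieties of dimension $g$, to objects of $\mathcal M$, to isomorphisms between such objects, and to subgroup schemes of a fixed order.

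We also note that an abelian variety over $\Qs$ has only countably many endomorphisms, polarizations and isogenous varieties.

\subsection{A countability result}

Fix a sequence $(S_k)$ of finite sets of primes and put $\nu_k=\log N_{S_k}$. A point $P\in Y(\Qs)$ is called \emph{integral} if there are $d$ and $T$ such that for almost all $k$ the field $\QQ(P_k)$ has degree at most $d$ and is unramified outside $S_k\cup T$, and $\Sigma(P_k)\subseteq S_k\cup T$. It is called \emph{large} if there is $\eps>0$ such that $h(P_k)\geq\eps\nu_k$ for almost all $k$.

\begin{proposition}\label{prop:countable}
Assume $(V)$. In case (C), the set of large integral points is countable. In case (A), the set of large integral points whose locus has simple monodromy is countable.
\end{proposition}
\begin{proof}
Suppose that the set is uncountable. Then a single $\eps$ works for uncountably many of its points. Put $\gamma=1/(4g^2)$ and fix an integer $n>10/(\gamma\eps)$. Since $Y$ has only countably many points over a countable field, we can choose among these points $P_1,\dotsc,P_n$ such that no $P_i$ is algebraic over $\Qb(P_1,\dotsc,P_{i-1})$. The locus $W\subseteq Y^n$ of $(P_1,\dotsc,P_n)$ is then a tower. Let $(X,D)$ be a log resolution of $W$, defined together with its map to $\bar Y^n$ over a number field $K_0$. The class $L=\sum\LL_i$ is big. By Proposition~\ref{prop:arakelov} the class $K_X+D-\frac\gamma2L$ is big as well, and so its height is bounded below on a dense open subset.

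For almost all $k$, the tuple $(P_{1,k},\dotsc,P_{n,k})$ lifts to a unique point $x_k\in X(\Qb)$, and $K_0(x_k)$ is the compositum of $K_0$ and the fields $\QQ(P_{i,k})$. Hence there are $r$ and $T$, independent of $k$, such that this field has degree at most $r$ over $\QQ$ and is unramified outside $S_k\cup T$. At a place above $p$ with ramification index $e$, the exponent of the different is at most $e-1+e\,\mathrm{ord}_p(e)$. As $e\leq r$, we get $\delta(x_k)\leq\nu_k+O(1)$. Further, away from a fixed finite set of primes, $x_k$ can reduce into $D$ only above primes in $\cup_i\Sigma(P_{i,k})$. This gives $N^{(1)}(D,x_k)\leq\nu_k+O(1)$.

Each proper closed subset of $X$ is avoided by almost all $x_k$. So $(V)$ with $\eta=\gamma/4$ implies for almost all $k$ that
$$\frac\gamma4\sum_i h(P_{i,k})\leq 2\nu_k+O(1)\leq\frac{2}{n\eps}\sum_i h(P_{i,k})+O(1).$$
As $2/(n\eps)<\gamma/5$, the heights $h(P_{1,k})$ are bounded for almost all $k$. Northcott's theorem then gives $P_1\in Y(\Qb)$, contrary to the choice of $P_1$.
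\end{proof}

We call an abelian variety $\bA$ over $\Qs$ \emph{integral} if there are $d$ and $T$ such that $A_k$ is $(d,S_k\cup T)$-integral for almost all $k$.

\begin{corollary}\label{cor:countable}
Assume $(V)$. Up to isomorphism, only countably many integral abelian varieties $\bA$ over $\Qs$ satisfy one of the following conditions for some $\eps>0$.
\begin{itemize}
\item[(a)] $\bA$ is simple, and $\log N_{\Sigma(A_k)}\geq\eps\nu_k$ for almost all $k$.
\item[(b)] $\End(\bA)\otimes\QQ$ contains a totally real field of degree $\dim\bA$, and $h_F(A_k)\geq\eps\nu_k$ for almost all $k$.
\end{itemize}
\end{corollary}
\begin{proof}
We may fix $g=\dim\bA$. Choose an isogeny from $\bA$ to a principally polarized abelian variety, and choose a level structure on the latter. This gives a point $P\in Y(\Qs)$, and it is enough to show that $P$ lies in a countable set. By Lemma~\ref{lem:points} the point $P$ is integral. It is large by Lemma~\ref{lem:height}; for (b) we use here that an isogeny of fixed degree changes $h_F$ by a bounded amount and that $h\geq1$. As $Y(\Qb)$ is countable, we may assume that the locus $V$ of $P$ has positive dimension.

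Under (a), the variety $V$ is not complete. Indeed, otherwise the closure of $V$ in an integral model of $\bar Y$ meets the boundary above finitely many primes only. Then $N_{\Sigma(P_k)}$, and with it $\nu_k$, is bounded for almost all $k$. By the theorems of Hermite and Faltings~\cite[Satz 6]{Fal83a}, almost all $P_k$ lie in a finite set, and so $\dim V=0$.

Lemma~\ref{lem:simple} now shows in both cases that $V$ has simple monodromy, and Proposition~\ref{prop:countable} applies.
\end{proof}

\section{Proof of main results}\label{sec:proofs}

Throughout this section we assume $(V)$.

\subsection{Proof of Theorem~\ref{thm:large} and Theorem C}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Suppose that one of the assertions fails. Then for each $k$ there is a set $S_k$ with more than $k$ isomorphism classes of the objects in question. The ultraproduct of these sets gives uncountably many pairwise nonisomorphic objects over $\Qs$.

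In (ii) we choose level structures. By Lemmas~\ref{lem:height} and \ref{lem:points} we obtain uncountably many large integral points, which contradicts Proposition~\ref{prop:countable}. In (i) and (iii), each abelian variety over $\Qs$ underlies only countably many of our objects. So we obtain uncountably many integral abelian varieties. In (i) they are simple, since abelian subvarieties specialize, and thus they satisfy (a) of Corollary~\ref{cor:countable}. In (iii) they satisfy (b). This contradicts that corollary.
\end{proof}

\begin{proof}[Proof of Theorem C]
As $Z$ is separated, $Z(\OL_K[1/N_S])$ embeds in $Z(\Qb)$. By \cite[Lem 8.1]{vKK19}, the map from $Z(\Qb)$ to the set of isomorphism classes in $\mathcal M(\Qb)$ has fibers of cardinality at most $|\mathcal P|_{\Qb}$. The points which we count are sent to objects as in Theorem~\ref{thm:large}~(iii).
\end{proof}

\subsection{Principally polarized abelian varieties}

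We fix $T$. Let $(\ff_k)$ be a sequence of nonzero ideals of $\OL_K$. We say that an abelian variety $\bA$ over $\Qs$ has \emph{type} $(K,(\ff_k))$ if, for almost all $k$, the variety $A_k$ has a model over $K$ which is semistable outside $T$ and has $\ff(A_k)=\ff_k$.

\begin{lemma}\label{lem:type}
Up to isomorphism, there are only countably many abelian varieties over $\Qs$ of given dimension $g$ and given type.
\end{lemma}
\begin{proof}
We use induction on $g$, for all types at once. The case $g=0$ is trivial. Let $K'=K_g$ be the field in Lemma~\ref{lem:fields}~(ii), put $\ff'_k=\ff_k\OL_{K'}$, and let $S_k$ be the set of primes dividing the norm $N(\ff'_k)$. Then $\nu_k\leq\log N(\ff_k')$.

Take $\bA$ of dimension $g$ and type $(K,(\ff_k))$. It is isogenous to the product of some simple abelian subvarieties $\bB_1,\dotsc,\bB_t$ with $t\leq g$. For almost all $k$ the subvarieties $B_{j,k}\subseteq A_k$ are defined over $K'$, they are semistable outside $T$, and $\prod_j\ff(B_{j,k})=\ff'_k$. In particular each $\bB_j$ is integral. After renumbering, $\log N(\ff(B_{1,k}))\geq\nu_k/g$ for almost all $k$. The exponents of $\ff(B_{1,k})$ are at most $g$, and so
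$$\log N_{\Sigma(B_{1,k})}\geq\frac{\nu_k}{g^2[K':\QQ]}.$$
By Corollary~\ref{cor:countable}~(a) there are only countably many possibilities for $\bB_1$. The isomorphism class of $\bB_1$ determines $\ff(B_{1,k})$ for almost all $k$, since toric ranks are geometric invariants. Hence it determines the type $(K',(\ff'_k\ff(B_{1,k})^{-1}))$ of $\bB_2\times\dotsb\times\bB_t$. By induction there are only countably many possibilities for this product, and therefore for $\bA$.
\end{proof}

\begin{lemma}\label{lem:pp}
The number of isomorphism classes of principally polarized abelian varieties $X$ over $K$ of dimension $g$, which are semistable outside $T$ and satisfy $\ff(X)=\ff$, is bounded independently of $\ff$.
\end{lemma}
\begin{proof}
Otherwise Lemma~\ref{lem:fields}~(iii) gives ideals $\ff_k$ for which these polarized varieties fall into more than $k$ classes over $\Qb$. The ultraproduct gives uncountably many principally polarized abelian varieties over $\Qs$ of type $(K,(\ff_k))$. This contradicts Lemma~\ref{lem:type}.
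\end{proof}

\subsection{Endomorphism rings}

To forget the polarization we need to control endomorphism rings.

\begin{lemma}\label{lem:endo}
The rings $\End_K(X)$, where $X$ is a principally polarized abelian variety over $K$ of dimension $g$ which is semistable outside $T$, fall into finitely many isomorphism classes.
\end{lemma}
\begin{proof}
Suppose that there are such $X_k$ with pairwise nonisomorphic rings $R_k=\End_K(X_k)$. They define a principally polarized abelian variety $\bX$ over $K^*$. The ring $R=\End_{K^*}(\bX)$ is an order in a semisimple $\QQ$-algebra, and specialization defines a ring morphism $R\to R_k$ for almost all $k$. We write $\dagger$ for Rosati involutions.

1. Let $\ell$ be an odd prime. If $R\to R_k/\ell$ is not surjective, choose $\beta_k\in R_k/\ell$ outside its image; otherwise put $\beta_k=0$. Over $\FF_\ell$ the sum of four squares is a split quadratic form, and it is isometric to its negative. So there are $w,u_0\in\GL_4(\FF_\ell)$ with $u_0^tu_0=-1$ and $w^tw=J$, where $J$ consists of $2\times2$ blocks as follows:
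$$J=\begin{pmatrix}0&1\\1&0\end{pmatrix}.\qquad\text{Put}\quad a=\begin{pmatrix}1&\beta_k\\0&1\end{pmatrix}\in\GL_2(R_k/\ell),\quad v=\begin{pmatrix}a&0\\0&(a^\dagger)^{-1}\end{pmatrix}.$$
Then $v^\dagger Jv=J$. Hence $u_k=u_0wvw^{-1}\in \mathrm M_4(R_k/\ell)$ satisfies $u_k^\dagger u_k=-1$, and $\beta_k$ is an $\FF_\ell$-linear combination of the entries of $u_k$. The graph $\Gamma_{\ell,k}\subset X_k^4[\ell]\times X_k^4[\ell]$ of $u_k$ is defined over $K$ and is maximal isotropic for the Weil pairing. Thus $X_k^8/\Gamma_{\ell,k}$ is principally polarized over $K$, it is semistable outside $T$, and its ideal $\ff$ equals $\ff(X_k)^8$. These quotients define a quotient $\bX_\ell=\bX^8/\Gamma_\ell$ over $K^*$.

2. Let $c$ be the bound in Lemma~\ref{lem:pp} for dimension $8g$. Among any $c+1$ odd primes there are two whose quotients are isomorphic, as polarized varieties, for almost all $k$. Hence the $\bX_\ell$ fall into at most $c$ isomorphism classes over $K^*$. The ring $R/\ell$ is semisimple for all but finitely many $\ell$. So we can find $\ell\neq\ell'$ with $\bX_\ell\cong\bX_{\ell'}$ and $R/\ell$ semisimple. Consider the composite
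$$\psi:\bX^8\to\bX_\ell\cong\bX_{\ell'}\to\bX^8,$$
in which the last map is an isogeny whose degree is a power of $\ell'$. Then $\psi\in \mathrm M_8(R)$, and its kernel on the $\ell$-torsion is $\Gamma_\ell$.

3. Write $\psi=(\psi_1,\psi_2)$ with $\psi_1,\psi_2:\bX^4\to\bX^8$. For almost all $k$ it holds $\psi_1+\psi_2u_k=0$ modulo $\ell$. Moreover $\psi_2$ is injective on $\bX^4[\ell]$, because $\Gamma_\ell$ is a graph. The semisimple ring $R/\ell$ acts faithfully on $\bX[\ell]$, and so the matrix $\psi_2$ has a left inverse $\psi'$ over $R/\ell$. Then $u_k=-\psi'\psi_1$ has its entries in the image of $R$. By the choice of $\beta_k$, the map $R/\ell\to R_k/\ell$ is surjective for almost all $k$. It is also injective, since $\bX[\ell]$ specializes isomorphically to $X_k[\ell]$.

It follows that $R_k$ is an order of $R\otimes\QQ$ containing $R$, for almost all $k$. Such orders lie in the dual lattice of $R$ for the trace form, and thus there are only finitely many. This contradicts the choice of the $X_k$.
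\end{proof}

\subsection{Proof of Theorem~\ref{thm:cond} and the Corollary}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
Let $A$ be as in (i). By Zarhin's trick~\cite{Zar85}, the variety $X=(A\times A^\vee)^4$ has a principal polarization over $K$, and $\ff(X)=\ff^8$. Lemma~\ref{lem:pp} bounds the number of possibilities for $X$. The direct factor $A$ of $X$ is the image of an idempotent $e$ of $R=\End_K(X)$, and the right $R$-module $eR$ determines $A$ up to isomorphism; compare \cite{LOZ96}. By the Jordan--Zassenhaus theorem, the $R$-module $R$ has only finitely many direct summands up to isomorphism. By Lemma~\ref{lem:endo} only finitely many rings $R$ occur. This proves (i).

For (ii), let $S$ consist of $T$, the primes ramified in $K$ and the primes below $\Sigma$. Each curve $C$ which we count is $([K:\QQ],S)$-integral, and $N_S/N_{\Sigma(C)}$ is bounded in terms of $K$ and $T$. So $N_{\Sigma(C)}\geq N_S^{1/2}$ for all but finitely many $\Sigma$, and then Theorem~\ref{thm:large}~(ii) and Lemma~\ref{lem:fields}~(iii) give the bound. The remaining sets $\Sigma$ are covered by \cite{Fal83a}.
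\end{proof}

\begin{proof}[Proof of the Corollary]
Assertion (i) is a case of Theorem~A. For (ii), let $E$ be one of the curves, assume that $j=j(E)\neq0,1728$, and let $S$ be the set of primes dividing $N$. If $p\geq5$ divides $N$, then $j$ and $j-1728$ are not both units at $p$. Indeed, otherwise the twist by $(-1)^{(p-1)/2}p$ would have good reduction at $p$ and the same conductor at all other primes. Hence $\log N_S$ is at most three times the Weil height of $j$, up to a constant. That height is at most $13h_F(E)+O(1)$ by \cite{Sil86}. For large $N_S$ we thus have $h_F(E)\geq\frac1{40}\log N_S$, and Theorem~\ref{thm:large}~(iii) applies to the moduli stack of elliptic curves. The finitely many other sets $S$ are covered by Shafarevich's theorem.

For (iii), a newform of square-free level $N$ with coefficient field of degree $e\leq g$ gives a semistable abelian variety over $\QQ$ of dimension $e$ and conductor $N^e$, see \cite{Car86}. This variety determines the newform up to Galois conjugation, and so Theorem~A applies. For (iv), the elliptic curve $v^2=u(u-x)(u+y)$ is semistable outside $2$, and the odd part of its conductor is the odd part of $N$. Its $j$-invariant determines $x/z$ up to six possibilities. We conclude by Theorem~\ref{thm:cond}~(i) with $T=\{2\}$.
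\end{proof}

\end{document}
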